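\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bor}{\mathcal B}

\title{Blow-up as a critical point: Avalanches in the spiking network behind the NNLIF neuron model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The firing rate of the nonlinear noisy leaky integrate-and-fire (NNLIF) model can blow up in finite time, and this is usually read as synchronization. We determine what happens in a network of $n$ neurons whose limit is this model, when the noise depends on the activity. Spikes come in avalanches, and the blow-up is a phase transition of these avalanches. Before it, their sizes follow the Borel law, the branching ratio is the share of the noise generated by the network, and the largest size is of order $\log n$. At a transversal blow-up the largest precursors are of order $n^{2/3}$, and converge to the excursions of a Brownian motion with parabolic drift. A giant avalanche follows. Its size is given by an equal-area rule, and has non-Gaussian fluctuations of order $n^{2/3}$ with Chernoff's law. The results hold for every connectivity. We also show that the generalized solution of Dou and Zhou is the limit of a network whose synapses saturate, and that the burst is strictly larger without saturation.
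\end{abstract}

{\small\textbf{Mathematics Subject Classification:} 35Q84; 35B44; 60K35; 60F17; 92B20}

\section{Introduction}

Large networks of spiking neurons are often replaced by a Fokker--Planck equation for the distribution of the voltage \cite{AB,BH}. Such an equation can blow up \cite{CCP}, and the singularity is interpreted as a synchronous discharge. But the equation does not say how synchrony sets in, and it does not determine the size of the discharge: several incompatible continuations have been proposed. The aim of this paper is to answer these questions in the finite network.

\paragraph{1.1 Model description}
The nonlinear noisy leaky integrate-and-fire (NNLIF) model for the density $p(v,t)$, $v\le V_F$, and the firing rate $N(t)$ reads
\begin{equation}\label{nnlif}
\begin{gathered}
\p_tp+\p_v[(-v+b_0+bN)p]=(a_0+a_1N)\p_{vv}p+N\delta_{v=V_R},\\
p(V_F,t)=0,\qquad N(t)=-(a_0+a_1N(t))\p_vp(V_F,t),\qquad p(\cdot,0)=p_I.
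\end{gathered}
\end{equation}
Here $V_R<V_F$ are the reset and firing potentials, $b_0\in\mathbb R$ and $a_0>0$ describe the external input, and $b\in\mathbb R$ and $a_1>0$ describe the recurrent input. The firing rate blows up when the quantity
\begin{equation}\label{defM}
M:=-a_1\p_vp(V_F,\cdot)=\frac{a_1N}{a_0+a_1N}
\end{equation}
reaches one.

The network is obtained by giving each spike the mean and the variance that \eqref{nnlif} attributes to it. There are $n$ neurons, with independent initial voltages of density $p_I$.
\begin{enumerate}
\item Between spikes, $dV^i=(b_0-V^i)\,dt+\sqrt{2a_0}\,dW^i$, with independent Brownian motions.
\item A neuron that reaches $V_F$ is reset to $V_R$, and its spike joins a queue.
\item While the queue is not empty, physical time stands still and the spikes are delivered one by one. Delivering a spike moves each voltage along an independent copy of the path $r\mapsto br+\sqrt{2a_1}B(r)$, $0\le r\le1/n$, where $B$ is a Brownian motion. Rule 2 stays in force during the delivery.
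\end{enumerate}
Thus a spike is an infinitely brief noisy current, of mean $b/n$ and variance $2a_1/n$. An \emph{avalanche} consists of all the spikes emitted at one physical instant, and its \emph{size} is their number.

\paragraph{1.2 Literature review}
Blow-up for \eqref{nnlif} was found in \cite{CCP}. Classical solutions were constructed in \cite{CGGS} for $a_1=0$, and for $a_1>0$ even inhibitory networks can blow up \cite{CPSS}. We refer to \cite{CR} for a survey. When $a_1=0$, a continuation was derived from a particle system in \cite{DIRT}; see also \cite{HLS,DNS,DPSZ}, and \cite{DTXZ} for the link with the multiple firing events of \cite{RY}.

For $a_1>0$, Dou and Zhou \cite{DZ} continued the solution by dilating time with the firing rate. Their burst ends as soon as $M$ falls below one. They asked for a criterion that selects the relevant continuation. A similar change of time was introduced in \cite{TW,ST} for a model without leak and with a refractory period. For that model Papadopoulos and Taillefumier \cite{PT} proposed to store the excess of spikes in a buffer, and solved the resulting fixed point equation, which involves a running supremum. Our limit equation \eqref{buffered} is theirs, with a leak and without the refractory period. They also write down a particle system close to ours, and leave its convergence as a conjecture. All these works concern the infinite network or the law of large numbers, where an avalanche is either invisible or macroscopic.

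Avalanches have a literature of their own, which grew around the exponent $3/2$ observed by Beggs and Plenz \cite{BP}. Exact laws are known for networks without leak and diffusion \cite{EHE}. The closest precedent for our picture is the network with finitely many voltage levels of DeVille, Peskin and Spencer \cite{DP,DPS}, whose bursts are related to the components of a random graph. In those models a positive fraction of the neurons sits at the threshold. In \eqref{nnlif} the density vanishes there, and an avalanche is fed by a boundary layer that it modifies. For leaky networks we know of simulations \cite{PUT}, and of power laws produced by binning the spikes of independent neurons \cite{TD}, but of no limit theorem for the cascades.

\paragraph{1.3 Results and contributions}
We prove that $M$ in \eqref{defM} is the branching ratio of the avalanches, and that the blow-up is their critical point.
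\begin{itemize}
\item While $M<1$, the sizes follow the Borel law with parameter $M$, and the largest is of order $\log n$, with an explicit constant (Theorem \ref{thm:sub}).
\item When $M$ crosses one transversally, the largest avalanches are of order $n^{2/3}$, and we find their joint limit law (Theorem \ref{thm:crit}). Transversality can be achieved by an arbitrarily small change of the initial density (Proposition \ref{prop:trans}).
\item Then one giant avalanche occurs. If it ends transversally, its size is $n\Delta-n^{2/3}\zeta+o(n^{2/3})$ in law, where $\Delta$ is given by an equal-area rule and $\zeta$ has Chernoff's distribution up to scale (Theorem \ref{thm:crit}).
\end{itemize}
One consequence is that a stationary network whose noise is mostly recurrent shows the exponent $3/2$ without any tuning (Corollary \ref{cor:power}). We also answer the selection question of \cite{DZ} for these networks. The network above does not follow their continuation, but a network with saturating synapses does (Theorem \ref{thm:sat}).

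The exponents are those of the critical random graph, and the passage from a walk to its excursions follows Aldous \cite{Aldous}. Brownian motion with parabolic drift \cite{Chernoff,Groeneboom} is also familiar from queues at the onset of saturation \cite{Newell,MM} and from fibre bundles \cite{Daniels}. What is new here is the reduction of the interacting diffusions to such a queue, with an error smaller than the critical window.

Section \ref{sec:2} contains the definitions and the main results. Section \ref{sec:3} treats the limit equation, and Section \ref{sec:4} the spike intensity of the network. The subcritical and critical cases are proved in Sections \ref{sec:5} and \ref{sec:6}. Section \ref{sec:7} is a discussion, and the appendix deals with transversality.

\section{The network in the dilated timescale and main results}\label{sec:2}

We use the notation
\[
c=a_0/a_1,\qquad \kappa=1/c,\qquad L=V_F-V_R,\qquad \alpha=b+\kappa(V_F-b_0),\qquad \eps_n=\sqrt{(\log n)/n},
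\]
and $\|w\|_\tau=\sup_{[0,\tau]}|w|$.

\subsection{Notion of the limit dynamics}
\subsubsection{Main ideas}
The dilated time of \cite{DZ} has an exact microscopic version. Let $\tau$ advance at speed $c$ with physical time, and by $1/n$ during the delivery of each spike. Write $u_n(\tau)=ct$, where $t$ is the physical time elapsed. The choice of $c$ gives the same noise in both phases. So the distance $X^i=V_F-V^i$ to the threshold solves
\begin{equation}\label{sde}
dX=-b\,d\tau+(\alpha-\kappa X)\,du+\sqrt{2a_1}\,dW+L\,dK
\end{equation}
with $u=u_n$ and independent Brownian motions $W^i$. Here $K$ counts the times at which $X$ reaches $0$. Let $F_n=\frac1n\sum_iK^i$. The work waiting in the queue is $Q_n=F_n-\tau+u_n\ge0$, and $du_n=\one_{\{Q_n=0\}}d\tau$. Equivalently,
\begin{equation}\label{un}
u_n(\tau)=\sup_{s\le\tau}\bigl(s-F_n(s)\bigr).
\end{equation}
Avalanches are the maximal intervals on which $Q_n>0$, and the size of an avalanche is $n$ times its length.

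The neurons interact only through $u_n$. For a deterministic $u$, the Fokker--Planck equation of \eqref{sde} in the variable $v$ is
\begin{equation}\label{fp}
\p_\tau p+\p_v\bigl([(1-u')b+u'\kappa(b_0-v)]p\bigr)=a_1\p_{vv}p+M\delta_{v=V_R},\qquad p(V_F,\tau)=0,
\end{equation}
and $M=-a_1\p_vp(V_F,\tau)$ is the rate of spikes per neuron in dilated time. One therefore expects $nM\cdot\frac1n=M$ new spikes during the delivery of one spike.

\subsubsection{Precise definitions and properties}
The following assumption is in force throughout.

\begin{assumption}\label{as}
$p_I$ is a continuous probability density on $(-\infty,V_F]$ with finite mean and $p_I(V_F)=0$. It is $C^1$ on $(-\infty,V_R]$ and on $[V_R,V_F]$, it is $C^2$ near $V_F$, and $p_I,p_I'\to0$ at $-\infty$. Finally $-a_1p_I'(V_F)<1$.
\end{assumption}

A \emph{control} is a Lipschitz function $u$ on $[0,\infty)$ with $u(0)=0$ and $0\le u'\le1$. Given a control, let $X$ solve \eqref{sde}, where $X(0)$ has the density $p_0(x)=p_I(V_F-x)$. Let $p[u](\cdot,\tau)$ be the law of $V_F-X(\tau)$, and let $F[u](\tau)=\E K(\tau)$. We shall see that $F[u]$ has a continuous derivative $M[u]$, the \emph{flux}.

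\begin{definition}
A control $u$ is \emph{buffered} if
\begin{equation}\label{buffered}
u(\tau)=\sup_{s\le\tau}\bigl(s-F[u](s)\bigr)\quad\text{for all }\tau\ge0,
\end{equation}
and \emph{saturated} if $u'=(1-M[u])_+$. In both cases the physical time is $t=u(\tau)/c$.
\end{definition}

\begin{proposition}\label{prop:wp}
\begin{enumerate}
\item[(i)] There is exactly one buffered control and exactly one saturated control. The saturated flux is $C^1$ on $(0,\infty)$.
\item[(ii)] The saturated control gives the generalized solution of \cite{DZ}. The two controls agree up to $\tau_*=\inf\{\tau:M(\tau)=1\}$. Before $\tau_*$ they give the classical solution of \eqref{nnlif}, with $N=cM/(1-M)$.
\item[(iii)] If $b<L$, the buffered control is unbounded, so that the solution is global in physical time.
\end{enumerate}
\end{proposition}

From now on $u,p,F,M$ without argument refer to the buffered control, and $Q=F-\tau+u$.

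\begin{definition}
The first blow-up is \emph{transversal} if $\tau_*<\infty$ and $\gamma:=M'(\tau_*^-)>0$.
\end{definition}

In this case $N(t)\sim\sqrt{c/(2\gamma(t_*-t))}$ as $t\uparrow t_*:=u(\tau_*)/c$. The saturated flux exceeds one on some interval $(\tau_*,\tau_*+\delta]$, so the saturated control solves \eqref{buffered} on $[0,\tau_*+\delta]$. By the uniqueness proof in Section \ref{sec:3}, the two controls agree there. We fix such a $\delta$, and define the \emph{equal-area length}
\begin{equation}\label{Delta}
\Delta=\inf\Bigl\{h>0:\int_{\tau_*}^{\tau_*+h}(M-1)\,d\tau\le0\Bigr\}\in(\delta,\infty].
\end{equation}
The control $u$ is constant from $\tau_*$ to $\tau_*+\Delta$. So $\Delta$ is computed from the profile at the blow-up by solving the linear equation \eqref{fp} with $u'=0$. It is finite if $b<L$.

\begin{proposition}\label{prop:trans}
\begin{enumerate}
\item[(i)] Given $p_I$ and $T$, there is a segment of densities satisfying Assumption \ref{as}, arbitrarily close to $p_I$ in $W^{1,\infty}\cap L^1$, such that for almost every point of the segment either $\tau_*>T$ or the first blow-up is transversal.
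\item[(ii)] For all values of the parameters there are data with a transversal first blow-up, $\Delta<\infty$ and $M(\tau_*+\Delta)<1$.
\end{enumerate}
\end{proposition}

\subsection{Small versus giant avalanches}
\subsubsection{Main results}
The first step is a law of large numbers that holds through all blow-ups.

\begin{theorem}[Mean-field limit]\label{thm:lln}
For each $T$ there is $C$ such that, with probability tending to one,
\[
\|u_n-u\|_T+\|F_n-F\|_T\le C\eps_n.
\]
If $u(\tau)=ct$ has exactly one solution $\tau$, the empirical measure of the voltages at physical time $t$ converges weakly to $p(\cdot,\tau)$, in probability.
\end{theorem}

The total progeny of a branching process with Poisson offspring of mean $m$ has the Borel law
\begin{equation}\label{borel}
\Bor_m(k)=\frac{e^{-mk}(mk)^{k-1}}{k!}=\frac{1+O(1/k)}{m\sqrt{2\pi}}\,k^{-3/2}e^{-kI(m)},\qquad I(m)=m-1-\log m.
\end{equation}

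\begin{theorem}[Subcritical avalanches]\label{thm:sub}
The following limits hold in probability.
\begin{enumerate}
\item[(i)] For every $T$, the number of avalanches that start in $[0,T]$, divided by $n$, converges to $\int_0^TM\,du$. For those of size $k$ the limit is $\int_0^TM\,\Bor_M(k)\,du$. Before the blow-up, $M\,du=N(1-M)\,dt$.
\item[(ii)] Let $0<T<\tau_*$ and $m=\max_{[0,T]}M$. The size of the largest avalanche that starts in $[0,T]$, divided by $\log n$, converges to $1/I(m)$.
\end{enumerate}
\end{theorem}

The constant in (ii) diverges as $T$ approaches a blow-up. To describe what replaces the logarithm, let $B$ be a two-sided Brownian motion and put
\[
Y(s)=B(s)+\frac\gamma2s^2,\qquad q(s)=Y(s)-\inf_{r\le s}Y(r),\qquad s\in\mathbb R.
\]
The set $\{q>0\}$ consists of the half-line $(\zeta,\infty)$, where $\zeta$ is the minimizer of $Y$, and of bounded intervals with lengths $\ell_1\ge\ell_2\ge\dots>0$. The variable $(\gamma/2)^{2/3}\zeta$ has Chernoff's distribution \cite{Chernoff,Groeneboom}, and the law of $\gamma^{2/3}(\zeta,\ell_1,\ell_2,\dots)$ does not depend on any parameter.

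\begin{theorem}[The critical window and the giant avalanche]\label{thm:crit}
Suppose that the first blow-up is transversal. With probability tending to one, an avalanche is in progress at $\tau_*+\delta$, and it takes place at a physical time $t_*+O(\eps_n)$. Let $S_0$ be its size, let $P_n$ be the number of spikes emitted before it, and let $S_1\ge S_2\ge\dots$ be the sizes of all earlier avalanches. Then, for every $j$,
\begin{equation}\label{main}
n^{-2/3}\bigl(P_n-nF(\tau_*),\,S_1,\dots,S_j\bigr)\ \Longrightarrow\ (\zeta,\ell_1,\dots,\ell_j).
\end{equation}
If moreover $\Delta<\infty$ and $M(\tau_*+\Delta)<1$, then, jointly with \eqref{main},
\begin{equation}\label{giant}
n^{-2/3}(S_0-n\Delta)\ \Longrightarrow\ -\zeta.
\end{equation}
\end{theorem}

So the equation predicts the time of the synchronous event with an error of order $n^{-1/2}$, up to a logarithm, but its relative size only with an error of order $n^{-1/3}$.

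\begin{corollary}[Power laws]\label{cor:power}
\begin{enumerate}
\item[(i)] Let $p_I$ be a steady state of \eqref{nnlif} with rate $N_\infty$. The proportion of avalanches of size $k$ converges to $\Bor_m(k)$, with $m=a_1N_\infty/(a_0+a_1N_\infty)$. If $b<L$ and $b_0>V_F$, then
\[
0<1-m\le\frac{a_0(L-b)}{a_1(b_0-V_F)}.
\]
\item[(ii)] At a transversal blow-up, $\int_0^{\tau_*}M\Bor_M(k)\,du\sim k^{-5/2}/(\gamma\sqrt{2\pi})$ as $k\to\infty$.
\end{enumerate}
\end{corollary}

Steady states exist when $b<L$ \cite{CCP}. By (i) and \eqref{borel}, the law $k^{-3/2}$ then holds up to sizes of order at least $a_0^{-2}$ as $a_0\to0$, for all $b<L$ and $b_0>V_F$. The exponent $5/2$ of the accumulated precursors in (ii) is the one found for fibre bundles in \cite{HH}.

\subsubsection{Proof strategy: The intensity given the spike trains}
Suppose that only the spikes are observed. Then the neurons are conditionally independent, and the spikes form a point process with an explicit intensity $n\lambda_n$. We show that $\lambda_n$ is close to $M[u_n]$, so the network is a queue with load close to $M$.

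Near $\tau_*$, over a time $h$, the queue has a drift $\gamma h^2/2$ and a noise $\sqrt{h/n}$. They balance at $h=n^{-1/3}$, so we need $\lambda_n-M=o(n^{-1/3})$. This does not follow from Theorem \ref{thm:lln}. The flux responds to half a derivative of the control, and $u_n'$ jumps between $0$ and $1$, so the error $n^{-1/2}$ in the control gives only $n^{-1/4}$ in the flux. We gain in two ways. The distant past acts on the flux only through an integrated quantity, and in the recent past physical time has almost stopped.

\subsection{Characterization of the continuation after blow-up}
Consider a \emph{saturating network}, in which a spike emitted when $nQ_n>J_n$ is not transmitted. The neuron is reset as before.

\begin{theorem}\label{thm:sat}
Let $J_n\to\infty$ and $J_n/n\to0$. In the saturating network, $u_n$ and $F_n$ converge in probability, locally uniformly, to the saturated control and its spike count. The empirical measures converge as in Theorem \ref{thm:lln}, now to the generalized solution of \cite{DZ}.
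\end{theorem}

Both networks have the classical solution of \eqref{nnlif} as their limit before $\tau_*$. After a transversal blow-up, the saturated burst stops when $M$ first falls below one. If this happens, the integral in \eqref{Delta} is still positive at that time. The buffered burst then lasts strictly longer and contains strictly more spikes.

\section{The limit equation in the dilated timescale $\tau$}\label{sec:3}

Fix $T$. In this section $C$ depends on $T$, on the parameters and on the Lipschitz constant of $p_0$, but not on the control. We use the singular Gronwall lemma \cite[Lemma 7.1.1]{Henry}: for integrable $y,z\ge0$ on $[0,T]$,
\begin{equation}\label{gronwall}
y(\tau)\le z(\tau)+C\int_0^\tau\frac{y(r)\,dr}{\sqrt{\tau-r}}\quad\Longrightarrow\quad y(\tau)\le z(\tau)+C'\int_0^\tau\frac{z(r)\,dr}{\sqrt{\tau-r}}.
\end{equation}
Given two controls $u_1,u_2$, a hat denotes the difference of the corresponding quantities. We set $\hat u=0$ on $(-\infty,0]$ and
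\[
D(\tau)=\|\hat u\|_\tau+\int_0^\infty\frac{|\hat u(\tau)-\hat u(\tau-h)|}{h^{3/2}}\,dh.
\]
The numerator is at most $\min(h,2\|\hat u\|_\tau)$, and also at most $\int_{\tau-h}^\tau|\hat u'|$. Hence
\begin{equation}\label{Dbounds}
D(\tau)\le C\|\hat u\|_\tau^{1/2},\qquad D(\tau)\le C\int_0^\tau\frac{|\hat u'(r)|}{\sqrt{\tau-r}}\,dr.
\end{equation}

\subsection{Reduction to an integral equation}
Let
\[
A(\tau)=2a_1\int_0^\tau e^{2\kappa u}\,dr,\qquad g(\tau)=\int_0^\tau e^{\kappa u}(b-\alpha u')\,dr.
\]
Between spikes, $e^{\kappa u}X+g$ is a Brownian motion run with the clock $A$, and a spike occurs when it meets $g$. The functions $g$ and $A'$ are uniformly Lipschitz, and $A'\ge2a_1$.

Let $H(\tau,s)$ be the probability that a neuron reset at time $s$ fires again by time $\tau$. The label $s=\circ$ stands for a neuron started at time $0$ with density $p_0$. Put $\bar H=1-H$. Let $\varphi(y,a)=(2\pi a)^{-1/2}e^{-y^2/2a}$ and $\psi=-\p_y\varphi$, with $\psi=0$ for $a\le0$. Define
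\begin{align*}
G(\tau,r)&=A'(\tau)\,\psi\bigl(g(r)-g(\tau),A(\tau)-A(r)\bigr),\\
\Psi(\tau,s)&=A'(\tau)\,\psi\bigl(Le^{\kappa u(s)}+g(s)-g(\tau),A(\tau)-A(s)\bigr),\\
\Psi(\tau,\circ)&=A'(\tau)\int_0^\infty p_0'(x)\,\varphi\bigl(x-g(\tau),A(\tau)\bigr)\,dx.
\end{align*}

\begin{lemma}\label{lem:kernel}
For $r<\tau\le T$ and all labels $s$,
\begin{gather}
|G|\le C(\tau-r)^{-1/2},\qquad|\p_rG|\le C(\tau-r)^{-3/2},\qquad|\Psi|\le C,\label{k1}\\
|\hat\Psi(\tau,s)|+\int_0^\tau|\hat G(\tau,r)|\,dr\le CD(\tau).\label{k2}
\end{gather}
For $s\ne\circ$, $\Psi$ is uniformly Lipschitz in $(\tau,s)$.
\end{lemma}

\begin{proof}
In $G$ the arguments $(y,a)$ of $\psi$ satisfy $|y|\le Ca$ and $a\asymp\tau-r$. There $|\psi|\le Ca^{-1/2}$ and $|\nabla\psi|\le Ca^{-3/2}$. Since $g=b\int_0^\tau e^{\kappa u}dr-\frac\alpha\kappa(e^{\kappa u}-1)$, we have
\[
|\hat y|\le C|\hat u(\tau)-\hat u(r)|+C(\tau-r)\|\hat u\|_\tau,\qquad|\hat a|\le C(\tau-r)\|\hat u\|_\tau.
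\]
This gives the bounds on $G$. In $\Psi(\tau,s)$ the arguments lie in the convex region $y\ge L-Ca$, where $\psi$ and its derivatives are bounded. For $\Psi(\tau,\circ)$ use that $p_0'$ is bounded, and that $\varphi$, $\p_y\varphi$, $\p_a\varphi$ have $L^1$ norms $1$, $Ca^{-1/2}$, $Ca^{-1}$. This gives $|\hat\Psi(\tau,\circ)|\le C\|\hat u\|_\tau+C|\hat u(\tau)|/\sqrt\tau\le CD(\tau)$.
\end{proof}

\begin{lemma}\label{lem:density}
$H(\cdot,s)$ has a continuous density $f(\cdot,s)\le C$, and $\bar H\ge1/C$. For $s\ne\circ$, $f(\tau,s)$ is uniformly Lipschitz in $s$ and vanishes for $s\ge\tau$. The flux $M=M[u]$ is continuous, bounded by $C$, and solves
\begin{align}
M(\tau)&=f(\tau,\circ)+\int_0^\tau f(\tau,s)M(s)\,ds,\label{renewal}\\
M(\tau)&=\Psi(\tau,\circ)+\int_0^\tau\bigl[\Psi(\tau,s)-G(\tau,s)\bigr]M(s)\,ds.\label{volterra}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{k1} the Volterra equation
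\begin{equation}\label{feq}
f(\tau,s)=\Psi(\tau,s)-\int_0^\tau G(\tau,r)f(r,s)\,dr
\end{equation}
has a unique bounded solution. It is continuous in $\tau$, and it inherits from $\Psi$ the stated properties in $s$. By \eqref{k2}, \eqref{gronwall} and \eqref{Dbounds},
\begin{equation}\label{fhat}
|\hat f(\tau,s)|\le C\sup_{r\le\tau}D(r)\le C\|\hat u\|_\tau^{1/2}.
\end{equation}
If $u$ is $C^1$, then \eqref{feq} is the classical equation for the density of the first passage of a Brownian motion through a $C^1$ curve \cite{Peskir}, written in the clock $A$. For $s=\circ$ it has been averaged over the starting point and integrated by parts, using $p_0(0)=0$. A general control is a uniform limit of $C^1$ controls. The solutions of \eqref{feq} converge by \eqref{fhat}. The passage times converge almost surely, because a Brownian motion that touches a Lipschitz curve crosses it at once. So $f$ is the density for every control.

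The lower bound on $\bar H$ follows by comparing the curve with a straight line. Equation \eqref{renewal} is the decomposition of a spike according to the preceding one, and \eqref{volterra} follows from \eqref{renewal} and \eqref{feq}.
\end{proof}

\subsection{Dependence on the control}

\begin{lemma}\label{lem:stab}
For $\tau\le T$,
\begin{align}
|\hat F(\tau)|&\le C\int_0^\tau\frac{\|\hat u\|_r}{\sqrt{\tau-r}}\,dr,\label{sa}\\
|\hat M(\tau)|&\le C\sup_{r\le\tau}D(r)\le C\|\hat u\|_\tau^{1/2},\label{sb}\\
|\hat M(\tau)|&\le CD(\tau)+C\|\hat u\|_\tau^{3/4}.\label{sc}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first prove \eqref{sa} for $\hat H(\tau,s)$, by a coupling of the kind used in \cite{HLS}. For $j=1,2$ define $\tau_j(a)$ by $A_j(\tau_j(a))-A_j(s)=a$, and let
\[
\phi_j(a)=g_j(\tau_j(a))-g_j(s)-Le^{\kappa u_j(s)},\qquad \bar a_j=A_j(\tau)-A_j(s).
\]
For the label $\circ$, take $s=0$ and replace $L$ by $X(0)$. Let $\rho_j$ be the time at which one and the same Brownian motion, started from $0$, meets $\phi_j$. Then $H_j(\tau,s)=\PP(\rho_j\le\bar a_j)$. The curves $\phi_j$ are uniformly Lipschitz, and
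\[
|\hat\phi(a)|\le C\|\hat u\|_{\tau_1(a)},\qquad|\bar a_1-\bar a_2|\le C\int_0^\tau\|\hat u\|_r\,dr.
\]
(Here the earlier bounds are used on a longer but fixed time interval.) A Brownian motion started at height $d$ above a Lipschitz curve stays above it during a time $h\le C$ with probability at most $Cd/\sqrt h$, by comparison with a line. The strong Markov property at $\rho_1$ gives
\[
\hat H(\tau,s)\le\PP(\rho_1\le\bar a_1<\rho_2)+\PP(\bar a_2<\rho_2\le\bar a_1)\le C\int_0^\tau\frac{\|\hat u\|_r}{\sqrt{\tau-r}}f_1(r,s)\,dr+C|\bar a_1-\bar a_2|.
\]
Since $f_1\le C$, the claim follows by symmetry.

\emph{Step 2.} Integrating \eqref{renewal}, taking differences and integrating by parts, we get
\[
\hat F(\tau)=\hat H(\tau,\circ)+\int_0^\tau\hat H(\tau,s)M_1(s)\,ds-\int_0^\tau\p_sH_2(\tau,s)\hat F(s)\,ds.
\]
The right side of \eqref{sa} is nondecreasing in $\tau$, so Gronwall's lemma gives \eqref{sa}. In the same way,
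\[
\hat M(\tau)=\hat f(\tau,\circ)+\int_0^\tau\hat f(\tau,s)M_1(s)\,ds-\int_0^\tau\p_sf_2(\tau,s)\hat F(s)\,ds.
\]
The last term is $O(\|\hat u\|_\tau)$, and \eqref{sb} follows from \eqref{fhat}.

\emph{Step 3.} It remains to prove \eqref{sc} for $\hat f$. By \eqref{feq} and \eqref{k2},
\[
|\hat f(\tau,s)|\le CD(\tau)+\Bigl|\int_0^\tau G_2(\tau,r)\hat f(r,s)\,dr\Bigr|.
\]
Split the integral at $r=(\tau-l)_+$, with $l=\|\hat u\|_\tau^{1/2}$. By \eqref{fhat} the recent part is at most $Cl^{1/2}\|\hat u\|_\tau^{1/2}$. In the old part we integrate by parts, and use \eqref{k1} and $|\hat H|\le C\|\hat u\|_\tau$. This gives $Cl^{-1/2}\|\hat u\|_\tau$. Both bounds equal $C\|\hat u\|_\tau^{3/4}$.
\end{proof}

\subsection{Well-posedness. Proof of Proposition \ref{prop:wp}}
(i) The right side of \eqref{buffered} is a control, and the running supremum does not increase uniform distances. By \eqref{sa}, an iterate of this map is a contraction on $[0,T]$. By \eqref{sb} and \eqref{Dbounds}, an iterate of $u'\mapsto(1-M[u])_+$ is a contraction in $L^\infty(0,T)$. So both problems have a unique solution on every interval $[0,T]$. The $C^1$ regularity is proved in Appendix \ref{app:reg}.

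(ii) For our value of $c$, the dilated equation of \cite[Section 4.2]{DZ} is \eqref{fp} with $u'=(1-M)_+$, and it has a global classical solution \cite[Theorem 2.1]{DZ}. The heat kernel formulas of \cite[Section 3.2.1]{DZ} for its flux and its density are, after the change of clock, equation \eqref{volterra} and the first-passage decomposition of the law of $X$. Since \eqref{volterra} has a unique solution, their control is the saturated one. While $M\le1$ it equals $\tau-F(\tau)$, which is nondecreasing, so it solves \eqref{buffered}. The last assertion is \cite[Proposition 2.2]{DZ}.

(iii) Let $\omega_\tau=\sqrt{2a_1}\|W\|_\tau$. Integrating \eqref{sde} from the last reset gives $X(s)\le X(0)+L+(|b|+|\alpha|)s+2\omega_s$. Integrating it from $0$ to the last reset before $\tau$ gives
\[
LK(\tau)\le L+b_+\tau+|\alpha|u(\tau)+\kappa\int_0^\tau X\,du+\omega_\tau.
\]
If $u$ were bounded, then $\int_0^\tau(1+s)\,du(s)=o(\tau)$, and hence $\limsup F(\tau)/\tau\le b_+/L<1$. This contradicts $u\ge\tau-F$. \qed

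\section{The spike intensity and the mean-field limit}\label{sec:4}

Section \ref{sec:41} applies to both networks. It uses only that $u_n$ is a control determined by the past spikes. We write $f$ and $\bar H$ for $f[u_n]$ and $\bar H[u_n]$. Their values at time $\tau$ depend only on $u_n$ up to time $\tau$.

\subsection{The intensity}\label{sec:41}
Let $(\mathcal G_\tau)$ be the filtration generated by the spike trains $K^i$. Let $s_i(\tau)$ be the last spike time of neuron $i$, or $\circ$ if it has not fired. The next lemma describes the network by hazard rates, in the spirit of the population equations of \cite{SDG}.

\begin{lemma}\label{lem:hazard}
The $\mathcal G$-intensity of $K^i$ is $h_i(\tau)=(f/\bar H)(\tau,s_i(\tau^-))\le C$.
\end{lemma}

\begin{proof}
We claim that at the time $\theta$ of the $m$-th spike of the network, and given all spikes so far, the $X^i(\theta)$ are independent. Moreover each has the law of \eqref{sde} with the control $u_n$, started according to the label $s_i$ and conditioned not to have fired since. This holds for $m=0$.

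Assume it for $m$. Until the next spike, the control is a deterministic function of the spikes so far. The neurons therefore move independently until the first of $n$ independent passage times, whose survival functions are $\bar H(\tau,s_i)/\bar H(\theta,s_i)$. These times have densities, with hazard rates $h_i$. If we condition on the value of the smallest time and on its index, the other neurons stay independent, and are conditioned to survive until then. The neuron that fires is at $L$. This proves the claim for $m+1$.

We have also found the conditional law of the next spike time and its index, which determines the intensities \cite[Chapter III]{Bremaud}. They are bounded by Lemma \ref{lem:density}, so spikes do not accumulate.
\end{proof}

Put
\[
\lambda_n(\tau)=\frac1n\sum_i\frac{f(\tau,s_i(\tau))}{\bar H(\tau,s_i(\tau))}\le C,\qquad Z_n(\tau)=F_n(\tau)-\int_0^\tau\lambda_n\,dr.
\]
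Then $Z_n$ is a martingale with jumps $1/n$ and bracket $\frac1n\int_0^\tau\lambda_n$.

\begin{proposition}\label{prop:int}
With probability tending to one, for all $r<\tau\le T$,
\begin{gather}
|Z_n(\tau)-Z_n(r)|\le C\eps_n\sqrt{\tau-r}+C\eps_n^2,\label{Zmod}\\
|\lambda_n(\tau)-M[u_n](\tau)|\le C\eps_n.\label{lam}
\end{gather}
\end{proposition}

\begin{proof}
Consider a martingale with jumps at most $C/n$, whose bracket grows at rate at most $C/n$. By Bernstein's inequality \cite[Appendix B]{SW}, its oscillation on a given interval of length $h$ exceeds $C'(\eps_n\sqrt h+\eps_n^2)$ with probability at most $n^{-4}$, for a suitable $C'$. A union bound over intervals with endpoints in the grid $n^{-1}\mathbb Z$ gives \eqref{Zmod}. In particular $F_n$ grows by at most $C\eps_n^2$ in each cell of the grid.

For a spike at time $r$, let $r^+$ be the next spike time of the same neuron. Define
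\[
R(\tau,s)=\frac1n\sum_{\text{spikes }r\le s\wedge\tau}\Bigl(\frac{\one_{\{r^+>\tau\}}}{\bar H(\tau,r)}-1\Bigr),\qquad
R(\tau,\circ)=\frac1n\sum_i\Bigl(\frac{\one_{\{s_i(\tau)=\circ\}}}{\bar H(\tau,\circ)}-1\Bigr).
\]
Each term vanishes when it enters the sum, and $\p_\tau(1/\bar H)=f/\bar H^2$. Hence, for fixed $s$,
\[
d_\tau R(\tau,s)=-\frac1n\sum_i\frac{\one_{\{s_i(\tau^-)\in(0,s]\}}}{\bar H(\tau,s_i(\tau^-))}\,\bigl(dK^i-h_i\,d\tau\bigr),
\]
and similarly for $\circ$. These are martingales of the above kind. So, with probability tending to one, $|R(\tau,s)|\le C\eps_n$ for all $\tau\le T$, for $s=\circ$ and for all $s$ in the grid. The bound extends to every $s$, since $R$ varies in $s$ by at most $C$ times the increment of $F_n$.

By the definitions,
\[
\lambda_n(\tau)=f(\tau,\circ)\bigl(1+R(\tau,\circ)\bigr)+\int_{(0,\tau]}f(\tau,s)\,d_s\bigl(F_n(s)+R(\tau,s)\bigr).
\]
We write $dF_n=\lambda_n\,ds+dZ_n$ and integrate the terms with $Z_n$ and $R$ by parts. Since $f(\tau,\cdot)$ is Lipschitz and $f(\tau,\tau)=0$, we get
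\[
\lambda_n(\tau)=f(\tau,\circ)+\int_0^\tau f(\tau,s)\lambda_n(s)\,ds+O(\eps_n).
\]
Subtracting \eqref{renewal} for the control $u_n$, we obtain \eqref{lam} from Gronwall's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lln}}
On the event of Proposition \ref{prop:int}, $\|F_n-F[u_n]\|_T\le C\eps_n$. By \eqref{un}, \eqref{buffered} and \eqref{sa},
\[
\|u_n-u\|_\tau\le\|F_n-F\|_\tau\le C\eps_n+C\int_0^\tau\frac{\|u_n-u\|_r}{\sqrt{\tau-r}}\,dr.
\]
Now \eqref{gronwall} gives the first assertion. With \eqref{sb} and \eqref{lam} it also gives
\begin{equation}\label{crude}
\|\lambda_n-M\|_T\le C\eps_n^{1/2}.
\end{equation}

The noise in \eqref{sde} is additive, so $X^i=\mathcal X^i[u_n]$, where the solution maps $\mathcal X^i$ are built pathwise from $(X^i(0),W^i)$ and are independent and identically distributed. Almost surely, $(w,\tau')\mapsto\mathcal X^i[w](\tau')$ is continuous at $(u,\tau)$. Indeed, the path between spikes depends continuously on the control and on the starting time, every contact with the threshold is a crossing, and $\tau$ is not a spike time. Let $\phi$ be bounded and continuous. Then the oscillation of $\phi(\mathcal X^i[w](\tau'))$ over an $\eta$-neighbourhood of $(u,\tau)$ has a mean that tends to zero with $\eta$. The dilated times that correspond to $t$ in the network converge to $\tau$ in probability. The second assertion follows by applying the law of large numbers to $\phi(\mathcal X^i[u](\tau))$ and to these oscillations. \qed

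\subsection{Proof of Theorem \ref{thm:sat}}
Let $nE_n$ count the spikes that are not transmitted. Then $Q_n=F_n-E_n-\tau+u_n$, and $z=nQ_n$ stays in $[0,J_n+1]$. We have
\[
d(z^2)=-2nz\,d\tau+n(2z_-+1)(dF_n-dE_n),
\]
where $z_-$ is the left limit. At a jump of $E_n$ we have $z_->J_n$. Therefore
\[
dE_n\le\frac z{J_n}(\lambda_n-1)\,d\tau+\frac{\lambda_n}{2J_n}\,d\tau+\frac{2z_-+1}{2J_n}\,dZ_n-\frac{d(z^2)}{2nJ_n}.
\]
The integrals of the last three terms are $O(1/J_n)$, $O(n^{-1/2})$ in $L^2$, and $O(J_n/n)$, uniformly over subintervals of $[0,T]$. Hence $0\le E_n(\tau)-E_n(r)\le\int_r^\tau(\lambda_n-1)_++o(1)$. Since $Q_n\to0$, Proposition \ref{prop:int} yields
\[
\int_r^\tau(1-M[u_n])-o(1)\le u_n(\tau)-u_n(r)\le\int_r^\tau(1-M[u_n])_++o(1),
\]
with errors that tend to zero in probability, uniformly in $r<\tau\le T$.

Take any deterministic sequence of controls with this property. By the Arzel\`a--Ascoli theorem it has limit points, and by \eqref{sb} each limit point $w$ satisfies $1-M[w]\le w'\le(1-M[w])_+$. As $w'\ge0$, it is the saturated control. So $u_n$ converges to that control in probability. The remaining assertions follow as in the previous proof. \qed

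\section{Subcritical case: Borel law and logarithmic avalanches}\label{sec:5}

We return to the network without saturation. By Poisson embedding \cite{BM}, on an enlarged filtered space $(\mathcal F_\tau)$ there is a Poisson measure $\Pi$ of unit intensity on $[0,\infty)^2$ such that the spikes are the points of $\Pi$ under the graph of $n\lambda_n(\tau^-)$.

Let $T_1<T_2<\dots$ be the starting times of the avalanches, and let $S^j$ be their sizes. Each lasts at least $1/n$, so at most $nT+1$ of them start in $[0,T]$. Let $S^j(m)$ be the size that avalanche $j$ would have if the spikes after $T_j$ were the points of $\Pi$ below the level $nm$. Each delivery would then produce an independent Poisson number of new spikes, with mean $m$. So, given $\mathcal F_{T_j}$, $S^j(m)$ has the law $\Bor_m$. This remains true for an $\mathcal F_{T_j}$-measurable $m$.

\subsection{Proof of Theorem \ref{thm:sub}-(i)}
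For a continuous $\phi$, by \eqref{crude} and Theorem \ref{thm:lln},
\begin{equation}\label{starts}
\frac1n\sum_{T_j\le T}\phi(T_j)=\int_0^T\phi\,\one_{\{Q_n(\tau^-)=0\}}\,dF_n=\int_0^T\phi\,\lambda_n\,du_n+O(n^{-1/2})\longrightarrow\int_0^T\phi M\,du
\end{equation}
in probability. The choice $\phi=1$ gives the total number of avalanches.

The events $\{S^j=k\}$ and $\{S^j(M(T_j))=k\}$ coincide unless $\Pi$ has a point between the two graphs during $(T_j,T_j+k/n]$. Therefore
\[
\E\sum_{T_j\le T}\bigl|\PP(S^j=k\mid\mathcal F_{T_j})-\Bor_{M(T_j)}(k)\bigr|\le k(nT+1)\,\E\sup_{\tau\le T,\ 0\le h\le k/n}|\lambda_n(\tau+h)-M(\tau)|=o(n),
\]
because $\lambda_n$ is bounded and $M$ is continuous. The variables $\one_{\{T_j\le T\}}(\one_{\{S^j=k\}}-\PP(S^j=k\mid\mathcal F_{T_j}))$ are martingale differences, so their sum is $O(\sqrt n)$ in $L^2$. We conclude by \eqref{starts} with $\phi=\Bor_M(k)$. Before $\tau_*$, $M\,du=cM\,dt=N(1-M)\,dt$. \qed

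\subsection{Proof of Theorem \ref{thm:sub}-(ii)}
Note that $m>0$, since $F(T)>0$. For $0<m'<1$, \eqref{borel} gives $\PP(S^j(m')\ge k\mid\mathcal F_{T_j})=e^{-k(I(m')+o(1))}$ as $k\to\infty$. Fix $\eta\in(0,1)$.

Let $m<m'<1$ and $k=\lceil(1+\eta)\log n/I(m')\rceil$. With probability tending to one, $\lambda_n\le m'$ on an interval slightly longer than $[0,T]$. Then $S^j\ge k$ implies $S^j(m')\ge k$ for all $T_j\le T$. By a union bound, the probability that this happens for some $j$ tends to zero.

Now let $0<m'<m$ and $k=\lfloor(1-\eta)\log n/I(m')\rfloor$. Choose a closed interval $\mathcal J\subset[0,T]$ on which $M>m'$. With probability tending to one, $\lambda_n\ge m'$ on $\mathcal J$, and by \eqref{starts} at least $c'n$ avalanches start in the first half of $\mathcal J$, for some $c'>0$. Let $\mathcal E_j$ be the event that $S^j\ge k$, or that $\lambda_n<m'$ at some time during avalanche $j$. It is $\mathcal F_{T_{j+1}}$-measurable and contains $\{S^j(m')\ge k\}$. So its probability given $\mathcal F_{T_j}$ is at least $n^{-1+\eta/2}$. The probability that $c'n$ avalanches start in $\mathcal J$ and that $\mathcal E_j$ fails for the first $c'n$ of them is at most $(1-n^{-1+\eta/2})^{\lfloor c'n\rfloor}\to0$. If $\mathcal E_j$ holds for one of them, then either $S^j\ge k$, or the avalanche outlasts $\mathcal J$, in which case again $S^j\ge k$. It remains to let $m'\to m$ and $\eta\to0$. \qed

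\subsection{Proof of Corollary \ref{cor:power}}
In (i), $M$ is constant and Theorem \ref{thm:sub} applies. Multiplying the stationary equation by $v$ and integrating gives $(L-b)N_\infty=b_0-\int vp_I\,dv\ge b_0-V_F$. The bound follows, since $1-m\le a_0/(a_1N_\infty)$.

In (ii), $du=(1-M)\,d\tau$ and $1-M\sim\gamma(\tau_*-\tau)$. By \eqref{borel} and Laplace's method, the integral is equivalent to $(2\pi)^{-1/2}k^{-3/2}\int_0^\infty\gamma s\,e^{-k\gamma^2s^2/2}\,ds$. \qed

\section{Critical case: Birth of the giant avalanche}\label{sec:6}

In this section the first blow-up is transversal. We work on the event of Proposition \ref{prop:int}, for a large fixed $T$.

\subsection{The intensity in the critical window}

\begin{proposition}\label{prop:fine}
Let $\rho=n^{-6/25}$. For $|\tau-\tau_*|\le\rho$ we have $|\lambda_n(\tau)-M(\tau)|\le Cn^{-9/25}$.
\end{proposition}

\begin{proof}
We apply \eqref{sc} to $\hat u=u_n-u$. On $[\tau_*-2\rho,\tau_*+\rho]$ we have $|1-M|\le C\rho$. Since $\eps_n^{1/2}=o(\rho)$, \eqref{crude} gives $|1-\lambda_n|\le C\rho$ there as well. Let $|\tau-\tau_*|\le\rho$ and $0<h\le\rho$. Then $0\le u(\tau)-u(\tau-h)\le C\rho h$. By \eqref{un} and \eqref{Zmod},
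\[
0\le u_n(\tau)-u_n(\tau-h)\le\sup_{0\le h'\le h}\bigl[h'-F_n(\tau-h+h')+F_n(\tau-h)\bigr]\le C\bigl(\rho h+\eps_n\sqrt h+\eps_n^2\bigr).
\]
We use this for $\eps_n^2\le h\le\rho$. For smaller $h$ we use $|\hat u'|\le1$, and for larger $h$ we use $\|\hat u\|_T\le C\eps_n$. We obtain
\begin{align*}
D(\tau)&\le C\eps_n+\int_0^{\eps_n^2}\frac{dh}{\sqrt h}+C\int_{\eps_n^2}^\rho\frac{\rho h+\eps_n\sqrt h}{h^{3/2}}\,dh+C\eps_n\int_\rho^\infty\frac{dh}{h^{3/2}}\\
&\le C\bigl(\eps_n\log n+\rho^{3/2}+\eps_n\rho^{-1/2}\bigr)\le Cn^{-9/25}.
\end{align*}
Also $\eps_n^{3/4}\le Cn^{-9/25}$. The result follows from \eqref{sc} and \eqref{lam}.
\end{proof}

\subsection{Scaling limit of the queue. Proof of Theorem \ref{thm:crit}}

\paragraph{Step 1: Convergence on compact sets.}
For $-n^{1/3}\tau_*\le s\le n^{1/3}\delta$ put $\tau=\tau_*+n^{-1/3}s$ and
\[
Y_n(s)=n^{2/3}\bigl[F_n(\tau)-\tau-F_n(\tau_*)+\tau_*\bigr]=B_n(s)+\int_0^s\beta_n,
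\]
where $B_n(s)=n^{2/3}(Z_n(\tau)-Z_n(\tau_*))$ and $\beta_n(s)=n^{1/3}(\lambda_n(\tau)-1)$. By \eqref{un},
\[
q_n(s):=n^{2/3}Q_n(\tau)=Y_n(s)-\inf_{r\le s}Y_n(r).
\]
An avalanche of size $S$ is an excursion of $q_n$ of length $n^{-2/3}S$.

Since $9/25>1/3$, Proposition \ref{prop:fine} gives $\beta_n(s)\to\gamma s$ locally uniformly. The increments of $B_n$ are those of a martingale with jumps $n^{-1/3}$, whose bracket has density $\lambda_n$. This density is bounded, and tends to $1$ locally uniformly. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, $Y_n\Rightarrow Y$ locally uniformly.

\paragraph{Step 2: Nothing large happens outside the window.}
There is $\gamma_0\in(0,\gamma)$ such that, on $[0,\tau_*+\delta]$, $M-1$ has the sign of $\tau-\tau_*$ and $|M-1|\ge2\gamma_0|\tau-\tau_*|$. Use Proposition \ref{prop:fine} for $|\tau-\tau_*|\le\rho$, and \eqref{crude} elsewhere. For large $n$ this gives
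\[
\operatorname{sgn}(s)\,\beta_n(s)\ge\gamma_0|s|\qquad\text{whenever }|s|\ge1.
\]
Fix $\eta\in(0,1/2)$ and an integer $R\ge4$. By Doob's inequality, the oscillation of $B_n$ on $[i,i+2]$ exceeds $\eta\gamma_0|i|/4$ with probability at most $C/(\eta i)^2$. So, outside an event of probability $C/(\eta^2R)$, this happens for no integer $|i|\ge R$. Then the drift determines the sign of the increment of $Y_n$ on every interval in $\{|s|\ge R\}$ with length between $\eta$ and $1$. By concatenation,
\begin{equation}\label{local}
Y_n(s')<Y_n(s^-)\quad\text{if }s+\eta\le s'\le-R,\qquad Y_n(s')>Y_n(s)\quad\text{if }R\le s\le s'-\eta.
\end{equation}
The same argument applies to $Y$. Three facts follow from \eqref{local}.
\begin{itemize}
\item Every excursion that starts before $-R-1$ has length at most $\eta$.
\item For $s\ge-R-1$, the infimum defining $q_n(s)$ may be taken over $[-R-2,s]$.
\item $q_n>0$ on $[R+1,n^{1/3}\delta]$.
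\end{itemize}
Thus an avalanche is in progress at $\tau_*+\delta$. Its starting point $\zeta_n$, and all earlier excursions longer than $\eta$, are determined by the path of $Y_n$ on $[-R-2,R+2]$.

\paragraph{Step 3: Convergence of the excursions.}
By Skorokhod's representation we may assume that $Y_n\to Y$ uniformly on $[-R-2,R+2]$, almost surely. We take running infima from $-R-2$. On this interval the increments of $Y$ have a law equivalent to that of Brownian motion. Hence, almost surely, the excursion intervals fill a set of full measure, the running infimum is not constant near any of their endpoints, and $-R-1$ is not an endpoint.

Let $(s_1,s_2)$ be an excursion interval of the limit, and let $h>0$ be small. For large $n$, $Y_n$ stays above its running infimum on $[s_1+h,s_2-h]$. That infimum decreases on $[s_1-h,s_1+h]$, and on $[s_2-h,s_2+h]$ unless $s_2=R+2$. Since $Y_n$ has no downward jumps, it meets its running infimum in these intervals. So exactly one excursion of $Y_n$ has endpoints within $h$ of $s_1$ and $s_2$. Finitely many excursions of the limit cover all but an arbitrarily small part of the interval, so all other excursions of $Y_n$ are uniformly short.

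Given $j$, choose $\eta$ so that $\PP(\ell_j\le2\eta)$ is small, and then choose $R$ large. Steps 2 and 3 give
\begin{equation}\label{conv}
(\zeta_n,n^{-2/3}S_1,\dots,n^{-2/3}S_j)\Longrightarrow(\zeta,\ell_1,\dots,\ell_j).
\end{equation}

\paragraph{Step 4: The giant avalanche.}
It starts at $\theta_n=\tau_*+n^{-1/3}\zeta_n$. Since $u'=O(|\tau-\tau_*|)$ near $\tau_*$, Theorem \ref{thm:lln} gives $u_n(\theta_n)=u(\tau_*)+O(\eps_n)$ with probability tending to one. This is the claim on the physical time. The queue is empty just before $\theta_n$, and $F(\tau_*)=\tau_*-u(\tau_*)$. Hence
\[
P_n=n\bigl(\theta_n-u_n(\theta_n)\bigr)=nF(\tau_*)+n^{2/3}\zeta_n+O(n\eps_n).
\]
As $n\eps_n=o(n^{2/3})$, \eqref{main} follows from \eqref{conv}.

Finally let $\tau_e=\tau_*+\Delta<\infty$ and $M(\tau_e)<1$. For some $c'>0$ we have $Q(\tau)\ge c'(\tau_e-\tau)$ on $[\tau_*+\delta,\tau_e]$, and $u(\tau)-u(\tau_e)\ge c'(\tau-\tau_e)$ just after $\tau_e$. By Theorem \ref{thm:lln}, $Q_n>0$ on $[\tau_*+\delta,\tau_e-C\eps_n]$, while $u_n$ is not constant on $[\tau_e-C\eps_n,\tau_e+C\eps_n]$. So the avalanche ends at $\tau_e+O(\eps_n)$, and $S_0=n\Delta-n^{2/3}\zeta_n+O(n\eps_n)$. This proves \eqref{giant}. \qed

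\section{Discussion}\label{sec:7}

\subsection{On the choice of a continuation}
The two networks studied here have the same classical limit and different bursts. So equation \eqref{nnlif} cannot select its own continuation. The missing information is what the synapses do with a macroscopic number of simultaneous spikes. If they transmit all of them, the rule of \cite{PT} is selected. If they saturate, the rule of \cite{DZ} is selected.

The sign of $b$ does not enter the branching ratio \eqref{defM}. An avalanche is driven by the variance of the input, and by Proposition \ref{prop:trans} the transition occurs in inhibitory networks too.

\subsection{Further directions}
Our results depend on three modelling choices. The synaptic noise is drawn afresh for each spike, so frozen connectivity is not covered. There is no refractory period, so an avalanche may be infinite when $b\ge L$. The threshold is active during a pulse. If it is tested only after an instantaneous kick, we expect the Borel law to be modified and Theorem \ref{thm:crit} to survive, but we have not proved this.

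We have also not treated tangential blow-ups. Another open case is the joint limit $a_0\to0$, $n\to\infty$, in which the stationary network becomes exactly critical.

\begin{appendices}
\section{Postponed proofs from Sections 2 and 3}
In this appendix $M$ is the saturated flux, so that $u'=(1-M)_+$ is continuous.

\subsection{Regularity of the flux}\label{app:reg}
Write $G(\tau,\tau-h)=h^{-1/2}\chi(\tau,h)$. Then $\chi$ is a smooth function of $h$, of $A'(\tau)$, and of the averages of $g'$ and $A'$ over $[\tau-h,\tau]$. Equation \eqref{volterra} becomes
\begin{equation}\label{chi}
M(\tau)=\Psi(\tau,\circ)+\int_0^\tau\Psi(\tau,s)M(s)\,ds-\int_0^\tau h^{-1/2}\chi(\tau,h)M(\tau-h)\,dh.
\end{equation}
By Assumption \ref{as}, $|p_0'(x)-p_0'(0)|\le\Lambda x$ for some $\Lambda\ge1$. We differentiate $\Psi(\tau,\circ)$. In the term containing $\p_a\varphi=\frac12\p_{yy}\varphi$ we subtract $p_0'(0)$ from $p_0'$, and use $|g|\le CA$. This gives
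\begin{equation}\label{dPsi}
|\p_\tau\Psi(\tau,\circ)|\le C\Lambda\tau^{-1/2}.
\end{equation}
Let $d(\tau)=|M(\tau+\eta)-M(\tau)|$. Since $|g'(r+\eta)-g'(r)|\le C\eta+Cd(r)$, we have
\[
|\chi(\tau+\eta,h)-\chi(\tau,h)|\le C\eta+\frac Ch\int_{\tau-h}^\tau d(r)\,dr.
\]
Taking differences in \eqref{chi} and using Fubini's theorem, we get
\[
d(\tau)\le C\Lambda\eta\,\tau^{-1/2}+C\int_0^\tau\frac{d(r)\,dr}{\sqrt{\tau-r}}.
\]
By \eqref{gronwall}, $M$ is absolutely continuous and $|M'|\le C\Lambda\tau^{-1/2}$. We may now differentiate \eqref{chi}. For almost every $\tau$,
\begin{align*}
M'(\tau)={}&\p_\tau\Psi(\tau,\circ)+\int_0^\tau\p_\tau\Psi(\tau,s)M(s)\,ds-\tau^{-1/2}\chi(\tau,\tau)M(0)\\
&-\int_0^\tau h^{-1/2}\p_\tau\chi(\tau,h)M(\tau-h)\,dh-\int_0^\tau G(\tau,r)M'(r)\,dr.
\end{align*}
For each $h>0$, $\p_\tau\chi$ is continuous in $\tau$, and it is bounded by $C\Lambda\tau^{-1/2}$. So the right side is continuous for $\tau>0$, and $M\in C^1(0,\infty)$. The formula also shows that
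\begin{equation}\label{dM}
|M'(\tau)-\p_\tau\Psi(\tau,\circ)|\le C\tau^{-1/2}+C\Lambda,
\end{equation}
where $C$ depends on $p_0$ only through its Lipschitz constant.

\subsection{Proof of Proposition \ref{prop:trans}}
(i) Let $\xi_R$ be the translate by $R$ of a fixed smooth probability density supported in $[0,1]$. For a small $\eta>0$ consider
\[
p_0^\mu=(1-\eta)p_0+\eta\mu\,\xi_R+\eta(1-\mu)\,\xi_{2R},\qquad0\le\mu\le1.
\]
These densities are within $O(\eta)$ of $p_0$ in $W^{1,\infty}\cap L^1$, uniformly in $R$. Let $M^\mu$ be their saturated fluxes, and take $\mu_1>\mu_2$. Let
\[
\Psi_R(\tau)=A'(\tau)\int\xi_R(x)\,\psi\bigl(x-g(\tau),A(\tau)\bigr)\,dx,
\]
computed with the control of $\mu_1$. Since $|\hat u'|\le|\hat M|$, equations \eqref{volterra}, \eqref{k1}, \eqref{k2} and \eqref{Dbounds} give
\begin{equation}\label{mono}
\bigl|\hat M(\tau)-\eta\hat\mu\,(\Psi_R-\Psi_{2R})(\tau)\bigr|\le C\int_0^\tau\frac{|\hat M(r)|}{\sqrt{\tau-r}}\,dr,
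\end{equation}
with $C$ independent of $R$. For large $R$, uniformly over controls, the explicit form of $\psi$ gives $0<\Psi_{2R}\le\frac12\Psi_R$ and $\p_\tau\log\Psi_R\ge R^2/C$ on $(0,T]$. Hence $\int_0^\tau(\tau-r)^{-1/2}\Psi_R(r)\,dr\le CR^{-1}\Psi_R(\tau)$. By \eqref{gronwall}, the right side of \eqref{mono} is then at most $CR^{-1}\eta\hat\mu\Psi_R(\tau)$. Fix $R$ so large that $\hat M\ge\frac14\eta\hat\mu\Psi_R$. For each $\tau_0>0$ we obtain $c'>0$ with
\[
M^{\mu_1}(\tau)-M^{\mu_2}(\tau)\ge c'(\mu_1-\mu_2),\qquad\tau_0\le\tau\le T.
\]
Let $\mathcal T$ be the set of $\tau\in[\tau_0,T]$ at which $M^\mu=1$ and $(M^\mu)'=0$ for some $\mu=\mu(\tau)$, which is then unique. For $\tau,\tau'\in\mathcal T$,
\[
c'|\mu(\tau')-\mu(\tau)|\le|1-M^{\mu(\tau)}(\tau')|=o(|\tau'-\tau|)\qquad\text{as }\tau'\to\tau.
\]
A function whose derivative vanishes at every point of its domain has an image of measure zero. Letting $\tau_0\to0$, we find that for almost every $\mu$ the flux $M^\mu$ has no tangency with the level one in $(0,T]$. This proves (i).

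(ii) For a small $\nu>0$, let $p_0(0)=0$ and $a_1p_0'(x)=3(x/\nu)^2e^{-x^2/2\nu^2}$ on $[0,1]$. Extend $p_0$ to a density satisfying Assumption \ref{as}, with a Lipschitz constant independent of $\nu$. Then $\Lambda\le C/\nu$. For any control, the integral in \eqref{volterra} is $O(\sqrt\tau)$. A Gaussian integral now gives
\[
M[u](\nu^2s)\longrightarrow m(s)=\frac{6a_1s}{(1+2a_1s)^{3/2}}\qquad(\nu\to0),
\]
locally uniformly in $s\ge0$ and uniformly over controls. For the saturated control, the same computation gives $\nu^2\p_\tau\Psi(\nu^2s,\circ)\to m'(s)$. By \eqref{dM}, $\nu^2M'(\nu^2s)\to m'(s)$ locally uniformly in $s>0$.

The function $m$ rises from $0$ to $2/\sqrt3>1$ and then falls to $0$. It crosses one upwards at a point $s_1$, with $m'(s_1)>0$. The integral $\int_{s_1}^s(m-1)$ first returns to zero at a point where $m<1$. Hence, for small $\nu$, the first blow-up is transversal, $\Delta$ is finite, and the buffered flux is less than one at $\tau_*+\Delta$. \qed
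\end{appendices}

\end{document}
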